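\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crit}[thm]{Criterion}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\title[Function fields of groups of type $A$]{Motivic equivalence and the function fields of simply connected groups of type $A$}
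\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent=0pt

\begin{abstract}
We classify the simply connected groups of inner type $A$ up to stable birational equivalence, modulo retract rational factors of prime degree, when the indices of their Tits algebras are prime to the characteristic. The complete invariant is the list, with multiplicities, of the subgroups of the Brauer group generated by the primary components of non-prime index of these algebras. In particular, if no prime divides an index exactly once, two absolutely simple such groups of the same rank are motivically equivalent precisely when their function fields are stably isomorphic. The proof rests on the determination of all natural operations on the reduced Whitehead group. The same computation gives the analogue of Amitsur's theorem for reduced norms in every index, and hence the stable birational classification of the torsors under a special linear group.
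\end{abstract}

\maketitle

\section{Introduction}

The birational study of the varieties attached to a central simple algebra $A$ begins with Amitsur's work on generic splitting fields \cite{amitsur}. The function field of the Severi--Brauer variety $\SB(A)$ splits the powers of $A$ and nothing else, so that the stable birational class of $\SB(A)$ amounts to the subgroup $\langle A\rangle$ of the Brauer group. De Clercq \cite{dc} later gave this subgroup a motivic meaning. He calls two semisimple groups of the same type motivically equivalent when their flag varieties have isomorphic motives modulo every prime, and proves that the higher Tits $p$-indices decide this relation. For the norm one groups $\SL_1(A)$ of a given degree, his invariant comes down to $\langle A\rangle$.

The function field of the group $\SL_1(A)$ itself is harder to read. This variety has a rational point, so it splits no algebra, and it was long expected to be rational. Platonov \cite{platonov} refuted this by finding algebras with nonzero reduced Whitehead group $\SK_1(A)$, a group which Voskresenski\u{\i} identified with the set of $R$-equivalence classes of $\SL_1(A)$. Suslin \cite{suslin} conjectured that $\SK_1(A)$ becomes nonzero over some field as soon as the index of $A$ is not squarefree. Merkurjev proved it for indices divisible by $4$ \cite{mer93,mer06}, and Baek and Merkurjev have recently settled the general case \cite{bm}. One therefore knows which of these groups are retract rational. Our aim is to tell the others apart.

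A simply connected semisimple group of inner type $A$ over a field $F$ is a product $\SL_1(A_1)\times\dots\times\SL_1(A_r)$, and we attach to it the following numbers.

\begin{defi}\label{mult}
A \emph{primary class} is a nontrivial cyclic subgroup $\Gamma$ of $\Br(F)$ whose order is a power of a prime $p$. Its \emph{index} is the common index of its generators. The \emph{multiplicity} $m_\Gamma(G)$ of $\Gamma$ in $G=\prod\SL_1(A_i)$ is the number of $i$ such that the $p$-primary component of $[A_i]$ generates $\Gamma$.
\end{defi}

Assume the indices are prime to the characteristic. Our main result, Theorem \ref{main}, says that the multiplicities of the primary classes of non-prime index are stable birational invariants, and that they determine the stable birational class of $G$ up to factors $\SL_1(D)$ with $D$ of prime degree. Such factors are retract rational. When no prime $p\geq5$ divides an index exactly once they can be dropped, and the classification is exact. Thus these varieties satisfy a unique factorization theorem: the groups attached to the primary classes of non-prime index generate a free commutative monoid of stable birational classes. For absolutely simple groups we obtain a purely birational description of motivic equivalence (Criterion \ref{critinner}), and we also classify the special unitary groups (Criterion \ref{critouter}).

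Our second result concerns the torsors under $\SL_1(A)$, which are the hypersurfaces $\Nrd(x)=a$. We show in Theorem \ref{amitsurnorms} that the only scalars which become reduced norms over the function field of this hypersurface are the powers of $a$, up to reduced norms. Consequently two torsors under $\SL_1(A)$ are stably birational if and only if they generate the same subgroup of $F^\times/\Nrd(A^\times)$. No assumption on $A$ or on $F$ is needed. In squarefree index the description of the kernel follows from the injectivity of the Rost invariant \cite{ms} and from the computation of the kernel in degree three Galois cohomology \cite{gms}. That route is closed in general, since the Rost invariant is no longer injective.

For two absolutely simple groups of inner type, one recovers the primary classes rather quickly from \cite{bm} and index reduction, in the spirit of De Clercq's classification of upper motives of type $A$ \cite{dc11}. The case of degree four was studied by Merkurjev \cite{mer99}. Such arguments only see the fields over which $\SK_1$ vanishes, and cannot even distinguish $\SL_1(A)$ from its square. The new ingredient is Theorem \ref{key}, which computes the unramified part of $K_1(A)$ over the function field of any $\SL_1(A)$-torsor. It implies that every natural self-map of $\SK_1(A)$, additive or not, has the form $x\mapsto mx+c$ with $m$ an integer. Natural maps from $\SK_1(A)$ to Galois cohomology were studied in \cite{mer99,kahn}. The use of the Brown--Gersten--Quillen spectral sequence, and of cycles on the product with $\SB(A)$, comes from \cite{suslin2,mer06,bm}.

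Section 2 constructs the stable birational equivalences, and Section 3 sets up the invariant which obstructs them. Sections 4 and 5 contain the $K$-theoretic computation. The groups are classified in Section 6 and the torsors in Section 7, and Section 8 derives the criteria.

We leave several questions open. Our invariants are blind to the factors of prime degree $p\geq5$, and we do not decide whether these are stably rational. For anisotropic groups we do not remove the word ``stably''. In particular we do not settle Amitsur's birationality conjecture (see \cite{kollar}) or the Zariski problem for quadrics (see \cite{totaro}), the two problems on which \cite{dc} closes.

\section{Reduced norms, stable birational equivalence}

The base field $F$ is assumed infinite, since finite fields have trivial Brauer group. Algebras are central simple. We write $X\sim Y$ when $X\times\Aff^k$ and $Y\times\Aff^l$ are birational over $F$ for some $k$ and $l$. For a prime $p$, we let $A_p$ be the division algebra representing the $p$-primary component of $[A]$.

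For a field extension $E/F$ put $N_A(E)=\Nrd(A_E^\times)$. This group is generated by the norms from the finite extensions of $E$ which split $A$ \cite[\S2.6]{gs}, so it only depends on $\langle A\rangle$. Moreover
\begin{equation}\label{inter}
N_A(E)=\bigcap_pN_{A_p}(E).
\end{equation}
Indeed, a splitting field of $A$ splits each $A_p$. Conversely, if $z$ lies in the intersection, then $z^{\ind A/\ind A_p}$ is a reduced norm of $\bigotimes_\ell A_\ell$ over $E$ for every $p$, and these exponents are coprime.

For $a\in F^\times$ we denote by $V_{A,a}$ the fibre of $\Nrd:\GL_1(A)\to\Gm$ over $a$. These smooth, geometrically integral varieties are the torsors under $\SL_1(A)=V_{A,1}$. Up to isomorphism, $V_{A,a}$ only depends on the class of $a$ in $H^1(F,\SL_1(A))=F^\times/N_A(F)$.

All our equivalences come from a fibre product argument used by Merkurjev in \cite{mer96}.

\begin{lem}\label{fibre}
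Let $\nu_1:H_1\to T$ and $\nu_2:H_2\to T$ be surjective homomorphisms from smooth connected groups to a torus, with smooth connected kernels. Assume that $\nu_1(H_1(E))=\nu_2(H_2(E))$ for every extension $E/F$. Then for any $a\in T(F)$, the varieties $\nu_1^{-1}(a)\times H_2$ and $H_1\times\nu_2^{-1}(a)$ are birational.
\end{lem}

\begin{proof}
Let $M\subset H_1\times H_2$ be given by $\nu_1(h_1)\nu_2(h_2)=a$. It is a torsor over $H_2$ under $\ker\nu_1$, hence it is integral. If $h_2$ is the generic point of $H_2$, then $\nu_2(h_2)=\nu_1(g)$ for some $g\in H_1(F(H_2))$. The map $h_1\mapsto h_1g$ identifies the generic fibre of $M\to H_2$ with $\nu_1^{-1}(a)_{F(H_2)}$. Thus $M$ is birational to $\nu_1^{-1}(a)\times H_2$, and by symmetry to $H_1\times\nu_2^{-1}(a)$.
\end{proof}

\begin{prop}\label{construct}
Assume that $\langle A\rangle=\langle B\rangle$, and that $a$ and $b$ generate the same subgroup of $F^\times/N_A(F)$. Then $V_{A,a}\sim V_{B,b}$. If in addition $A$ and $B$ have the same degree and are not division algebras, then $V_{A,a}$ and $V_{B,b}$ are birational.
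\end{prop}

\begin{proof}
Let $D$ and $D'$ be the underlying division algebras. They have the same degree $n$. The group $F^\times/N_D(F)$ is killed by $n$, so we may assume $b=a^r$ with $r$ prime to $n$. Write $rs=1+ne$ and consider
$$\nu:\GL_1(D)\times\Gm\to\Gm,\qquad (x,t)\mapsto\Nrd(x)^st^n.$$
Its image on $E$-points is $N_D(E)$, because $z=(z^r)^s(z^{-e})^n$. Since $s$ and $n$ are coprime, the map $(y,u)\mapsto(uy,a^{-e}u^{-s})$ is an isomorphism from $V_{D,a^r}\times\Gm$ onto $\nu^{-1}(a)$. The case $a=1$ shows that $\ker\nu$ is smooth and connected.

Apply Lemma \ref{fibre} first to $\Nrd_D$ and $\nu$, then to $\Nrd_D$ and $\Nrd_{D'}$. We find that $V_{D,a}\times\Aff^{n^2+1}$ and $V_{D',b}\times\Aff^{n^2+1}$ are birational.

By Gaussian elimination, a dense open subset of $\GL_m(D)$ is the product of an affine space and of the diagonal subgroup $\GL_1(D)^m$. On this subset the reduced norm is $\Nrd(x_1\cdots x_m)$, where the $x_i$ are the diagonal coordinates. Taking $x_1\cdots x_m$ as a coordinate in place of $x_1$, we see that $V_{M_m(D),a}$ is birational to $V_{D,a}\times\Aff^{(m^2-1)n^2}$. Both assertions follow, as $(m^2-1)n^2\geq n^2+1$ for $m\geq2$.
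\end{proof}

\begin{prop}\label{primary}
For any algebra $A$ we have $\SL_1(A)\sim\prod_p\SL_1(A_p)$.
\end{prop}

\begin{proof}
We may assume that the number $k$ of primes dividing $\ind A$ is positive, and we let $p$ range over these primes. Let $H=\prod_p\GL_1(A_p)$, and let $W\subset H$ be the subgroup of tuples whose entries have equal reduced norms. The common value is a surjective homomorphism $W\to\Gm$ with kernel $\prod_p\SL_1(A_p)$. Its image on $E$-points is $N_A(E)$, by \eqref{inter}. In view of Lemma \ref{fibre}, it suffices to show that $W$ is stably rational.

The group $W$ is the kernel of the map $H\to\Gm^k/\Gm$ given by the reduced norms. The degrees of the $A_p$ are pairwise coprime. By the Chinese remainder theorem, the restriction of this map to the centre $\Gm^k$ of $H$ is surjective on cocharacters, so it has a section. Hence $W\times\Gm^{k-1}$ is isomorphic to the rational variety $H$.
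\end{proof}

\section{Reduced Whitehead groups, $R$-equivalence}

From now on \emph{functor} means set-valued functor on the category of field extensions of $F$. In particular, natural maps are not assumed to be additive.

Let $S_A$ be the functor $E\mapsto\SK_1(A_E)$. Recall that $\SK_1(A_E)$ is the kernel of the reduced norm on $K_1(A_E)=A_E^\times/[A_E^\times,A_E^\times]$. We write these groups additively. For $G=\prod\SL_1(A_i)$ we put $S_G=\prod S_{A_i}$, and we call the image of the generic point in $S_G(F(G))$ the \emph{generic class}.

We use the following classical facts. The group $S_A(E)$ is killed by $\ind A$, and it vanishes if $\ind A$ is squarefree \cite{wang}. The map $G(E)\to S_G(E)$ identifies $S_G(E)$ with the set $G(E)/R$ of $R$-equivalence classes \cite[\S18]{vosk}. Finally, if $E'/E$ is purely transcendental, then
\begin{equation}\label{homotopy}
K_1(A_E)\xrightarrow{\ \simeq\ }\{x\in K_1(A_{E'}):\Nrd(x)\in E^\times\}.
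\end{equation}
For one variable this comes from the localization sequence of $A_E[t]$ and the equality $K_1(A_E[t])=K_1(A_E)$ \cite{quillen}, injectivity being given by specialization. The general case follows by induction. In particular $S_G(E)=S_G(E')$, which is Platonov's stability theorem.

The nonvanishing result we need is the former conjecture of Suslin.

\begin{thm}[Merkurjev \cite{mer93} for $p=2$; Baek--Merkurjev {\cite[Theorem 9.1]{bm}}]\label{suslinconj}
Let $p$ be a prime different from the characteristic of $F$. If the index of $A$ is $p^n$ with $n\geq2$, then $S_A(E)\neq0$ for some extension $E/F$.
\end{thm}

Let $H=\prod\GL_1(A_i)$. The commutator map $H\times H\to G$ is dominant: over an algebraic closure, a diagonal matrix of determinant one is the commutator of a diagonal matrix and a cyclic permutation matrix. This has two consequences.

\begin{lem}\label{generic}
Let $G$ and $G'$ be simply connected groups of inner type $A$. Two natural maps $S_G\to S_{G'}$ which agree on the generic class are equal.
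\end{lem}

\begin{proof}
Let $x\in S_G(E)$ be the class of $g\in G(E)$. Let $(h_1,h_2)$ be the generic point of $(H\times H)_E$. Its residue field $E'$ is purely transcendental over $E$. The point $g[h_1,h_2]$ of $G(E')$ lies over the generic point of $G$, so it defines an embedding $F(G)\to E'$ which carries the generic class to $x_{E'}$. The two maps therefore agree on $x_{E'}$. They agree on $x$ since $S_{G'}(E)=S_{G'}(E')$.
\end{proof}

The second consequence is a case of the well known birational invariance of $R$-equivalence on groups.

\begin{lem}\label{invariance}
Let $G$ and $G'$ be simply connected groups of inner type $A$. If $G\sim G'$, the functors $S_G$ and $S_{G'}$ are isomorphic.
\end{lem}

\begin{proof}
Let $\Omega$ be a variety embedded as a dense open subset in both $G\times\Aff^k$ and $G'\times\Aff^l$. We get natural maps $c:\Omega(E)\to S_G(E)$ and $c':\Omega(E)\to S_{G'}(E)$. It suffices to show that they are surjective and have the same fibres.

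For $g\in G(E)$, the morphism $(h_1,h_2,z)\mapsto(g[h_1,h_2],z)$ to $(G\times\Aff^k)_E$ is dominant, and the $E$-points of its source are dense. Hence $c$ is surjective.

Suppose that $c(u_0)=c(u_1)$. The components of $u_0$ and $u_1$ in $G$ differ by a product of commutators of elements of $H(E)$. As $H$ is open in an affine space, we can join each of these elements to $1$ by a line. Joining the components in $\Aff^k$ by a line as well, we obtain a rational map $\Aff^1_E\dashrightarrow\Omega_E$ which sends $0$ to $u_0$ and $1$ to $u_1$. The components of $u_0$ and $u_1$ in $G'$ are thus $R$-equivalent, that is $c'(u_0)=c'(u_1)$. The same holds with $c$ and $c'$ exchanged.
\end{proof}

\section{Cycles and $K$-theory with coefficients in an algebra}

In this section we fix an algebra $A$ of degree $n$ and a scalar $a\in F^\times$. We put
$$H=\GL_1(A),\qquad V=V_{A,a},\qquad X=\SB(A).$$
For a smooth affine variety $Y$ and an algebra $C$, we write $K_i(Y,C)$ for $K_i(C\otimes_FF[Y])$.

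\begin{lem}\label{extend}
For every algebra $C$ and every $i\geq 0$, the restriction map $K_i(H,C)\to K_i(V,C)$ is surjective.
\end{lem}

\begin{proof}
Let $Z$ be the variety of idempotents of $A$ of reduced rank one. For such an idempotent $e$ we have $\Nrd(1+(t-1)e)=t$. Therefore
$$(h,e)\longmapsto\Big(h\cdot\big(1+(a\Nrd(h)^{-1}-1)e\big),\,e\Big)$$
is a retraction of $H\times Z$ onto $V\times Z$. It follows that
$$K_i(H\times\SB(C)\times Z)\to K_i(V\times\SB(C)\times Z)$$
is surjective.

The morphism $Z\to X$, $e\mapsto eA$, is a torsor under a vector bundle, so by homotopy invariance we may replace $Z$ with $X$. Now apply Quillen's computation of the $K$-theory of Severi--Brauer schemes \cite[\S8, Theorem 4.1]{quillen} twice. It shows that $K_i(Y,C)$ is a direct summand of $K_i(Y\times\SB(C))$, and that the latter is a direct summand of $K_i(Y\times\SB(C)\times X)$. Both decompositions commute with pull-backs in $Y$. The map of the statement is thus a direct summand of a surjective map.
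\end{proof}

As a first application we recover a known case of index reduction.

\begin{cor}\label{noreduction}
For every algebra $C$ we have $\ind C_{F(V)}=\ind C$. In particular $\Br(F)\to\Br(F(V))$ is injective.
\end{cor}

\begin{proof}
Consider the maps $K_0(C)\to K_0(H,C)\to K_0(V,C)\to K_0(C_{F(V)})$. The first is onto since $H$ is open in an affine space, the second by Lemma \ref{extend}, and the third by localization. Hence the simple $C$-module remains simple over $F(V)$.
\end{proof}

For a smooth affine variety $Y$, the filtration by codimension of support gives the Brown--Gersten--Quillen spectral sequence (\cite[\S7.5]{quillen}, \cite[\S7]{bm})
$$E_1^{r,s}(Y)=\bigoplus_{y\in Y^{(r)}}K_{-r-s}(A_{F(y)})\Longrightarrow K_{-r-s}(Y,A).$$
The reduced dimension identifies $K_0(A_{F(y)})$ with $\ind(A_{F(y)})\Z$. Under this identification the differential $E_1^{r-1,-r}\to E_1^{r,-r}$ is $x\mapsto\dv(\Nrd x)$, up to sign. Indeed, this can be checked over a finite separable splitting field of $A$, where it is the usual formula. We therefore have
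$$E_2^{0,-1}(Y)=\{x\in K_1(A_{F(Y)}):\Nrd(x)\in F[Y]^\times\}.$$
Likewise $E_2^{r,-r}(Y)$ is the group of cycles $\sum m_y[y]$ of codimension $r$ such that $\ind A_{F(y)}$ divides $m_y$, modulo the cycles $\dv(f)$ with $w\in Y^{(r-1)}$ and $f\in N_A(F(w))$.

\begin{lem}\label{vanish}
For every $r\geq1$ we have $E_2^{r,-r}(V)=0$.
\end{lem}

\begin{proof}
Put $j=\dim V-r$ and let $\pi:V\times X\to V$ be the projection. Over any field, the degrees of the closed points of a Severi--Brauer variety generate the ideal of multiples of the index. So the push-forward $\pi_*$ maps the group of $j$-dimensional cycles of $V\times X$ onto $E_1^{r,-r}(V)$.

Let $z$ be a point of $V\times X$ of dimension $j+1$, let $w=\pi(z)$, and let $f\in F(z)^\times$. By \cite[Proposition 1.4]{fulton}, the cycle $\pi_*\dv(f)$ is zero unless $F(z)/F(w)$ is finite, in which case it is $\dv(N_{F(z)/F(w)}f)$. Since $F(z)$ splits $A$, this norm belongs to $N_A(F(w))$. We obtain a surjection
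$$\CH_j(V\times X)\to E_2^{r,-r}(V).$$

Now filter $\CH_j(V\times X)$ by the dimension of the image of a cycle in $X$. The $i$-th graded piece is a quotient of the sum of the groups $\CH_{j-i}(V_{F(x)})$ over the points $x\in X$ of dimension $i$. The field $F(x)$ splits $A$, so $V_{F(x)}$ is isomorphic to $\SL_n$, whose Chow groups vanish in positive codimension \cite{groth,suslin2}. As $j-i<\dim V$, we get $\CH_j(V\times X)=0$.
\end{proof}

Let $\alpha\in K_1(A_{F(V)})$ be the class of the generic point of $V$. Its reduced norm is $a$.

\begin{thm}\label{key}
Every element of $K_1(A_{F(V)})$ whose reduced norm lies in $F^\times$ can be written $c+m\alpha$, with $c\in K_1(A)$ and $m\in\Z$.
\end{thm}

\begin{proof}
Such an element $x$ belongs to $E_2^{0,-1}(V)$. The differentials starting there land in the groups $E_r^{r,-r}(V)$ with $r\geq2$, which vanish by Lemma \ref{vanish}. Hence $x$ comes from $K_1(V,A)$. By Lemma \ref{extend}, it is the restriction of some $y\in K_1(H,A)$.

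Let $\xi\in K_1(H,A)$ be the class of the universal unit; it restricts to $\alpha$. The reduced norm of $y_{F(H)}$ is a unit of $F[H]$. The polynomial $\Nrd$ is irreducible, so this unit is a constant multiple of $\Nrd^m$ for some integer $m$. Since $F(H)/F$ is purely transcendental, \eqref{homotopy} provides $c\in K_1(A)$ such that $y'=y-m\xi-c$ vanishes in $K_1(A_{F(H)})$.

The local ring of $H$ at the generic point of $V$ is a discrete valuation ring with uniformizer $t=\Nrd-a$. The residue map $K_2(A_{F(H)})\to K_1(A_{F(V)})$ sends the product $\{t\}\cdot y'_{F(H)}$ to the restriction of $y'$ to $F(V)$, up to sign. This restriction is $x-m\alpha-c$, which is therefore zero.
\end{proof}

\section{Operations on reduced Whitehead groups}

A birational map between two groups has no reason to respect the group laws, and the isomorphism of Lemma \ref{invariance} need not be additive. The next result supplies the linearity that we need.

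\begin{thm}\label{operations}
Let $A$ be an algebra, $G$ a simply connected group of inner type $A$, and $\varphi:S_A^k\times S_G\to S_A$ a natural map. There are integers $m_1,\dots,m_k$ such that, over every extension of $F$,
$$\varphi(x_1,\dots,x_k,y)=m_1x_1+\dots+m_kx_k+\varphi(0,\dots,0,y).$$
In particular every natural endomorphism of $\SK_1(A)$ is the multiplication by an integer.
\end{thm}

\begin{proof}
By induction on $k$, absorbing $k-1$ copies of $\SL_1(A)$ into $G$, we may assume $k=1$. Let $E=F(G)$, and let $\alpha$ and $\beta$ be the generic classes of $\SL_1(A)$ and $G$. Theorem \ref{key}, applied over $E$ with $a=1$, gives
$$\varphi(\alpha,\beta)=m\alpha+c$$
with $m\in\Z$ and $c\in K_1(A_E)$. Taking reduced norms shows that $c\in S_A(E)$.

By Lemma \ref{generic} over $E$, we have $\varphi(x,\beta)=mx+c$ for all $x$ defined over extensions of $E$. In particular $c=\varphi(0,\beta)$. The natural maps $\varphi$ and $(x,y)\mapsto mx+\varphi(0,y)$ thus agree on the generic class $(\alpha,\beta)$ of $\SL_1(A)\times G$. They are equal by Lemma \ref{generic} over $F$.
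\end{proof}

\section{Multiplicities, classification of the groups}

We separate the primary classes with the generalized Severi--Brauer varieties $\SB_k(A)$ of right ideals of reduced dimension $k$. Recall the index reduction formula \cite{blanchet,mpw}:
\begin{equation}\label{indred}
\ind B_{F(\SB_k(A))}=\gcd_{i\in\Z}\ \frac{k}{\gcd(i,k)}\,\ind(B\otimes A^{\otimes i}).
\end{equation}

\begin{lem}\label{separate}
Let $p$ be a prime different from the characteristic of $F$. Let $A$ and $B$ be division algebras whose degrees are powers of $p$, both at least $p^2$. Assume that $\langle A\rangle\neq\langle B\rangle$ and that the period of $A$ divides the period of $B$. Then there is an extension $E/F$ with $S_A(E)=0$ and $S_B(E)\neq0$.
\end{lem}

\begin{proof}
Over $L=F(\SB_p(A))$ the index of $A$ divides $p$, so $S_A$ vanishes on all extensions of $L$. By Theorem \ref{suslinconj} it suffices to show that $\ind B_L\geq p^2$.

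Suppose not. All terms in \eqref{indred} are powers of $p$, so one of them is at most $p$. If it corresponds to an integer $i$ prime to $p$, then $[B]=-i[A]$ and $\langle A\rangle=\langle B\rangle$, which is excluded. So $p$ divides $i$, and $[B]+i[A]$ has index at most $p$. Let $e$ be the period of $B$. If $e=p$, then $i[A]=0$ and $\ind B\leq p$, a contradiction. If $e\geq p^2$, then $e/p$ kills both $[B]+i[A]$ and $i[A]$, hence it kills $[B]$, again a contradiction.
\end{proof}

\begin{prop}\label{ks}
Let $p$ be a prime different from the characteristic of $F$. Let $D_1,\dots,D_s$ be division algebras whose degrees are powers of $p$, all at least $p^2$, and which generate pairwise distinct subgroups of $\Br(F)$. If the functors $\prod_jS_{D_j}^{k_j}$ and $\prod_jS_{D_j}^{l_j}$ are isomorphic, then $k_j=l_j$ for all $j$.
\end{prop}

\begin{proof}
We argue by induction on $s$, the case $s=0$ being empty. Number the algebras so that $D_1$ has the largest period, and put
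$$S=S_{D_1},\quad k=k_1,\quad l=l_1,\quad T=\prod_{j\geq2}S_{D_j}^{k_j},\quad T'=\prod_{j\geq2}S_{D_j}^{l_j}.$$
The groups $S(E)$ are killed by a power of $p$. So if an integer matrix acts as zero on $S(E)^k$ for one field $E$ with $S(E)\neq0$, all its entries are divisible by $p$.

Let $f:S^k\times T\to S^l\times T'$ be an isomorphism. Subtracting the constant $f(0,0)$, we may assume that $f(0,0)=(0,0)$. By Theorem \ref{operations} there are integer matrices $M$ and $M'$ such that
$$f(x,y)=\big(Mx+c(y),\,g(x,y)\big),\qquad f^{-1}(x',y')=\big(M'x'+c'(y'),\,g'(x',y')\big),$$
where $c$, $c'$, $g$, $g'$ are natural maps sending $0$ to $0$. In particular
\begin{equation}\label{compose}
x=M'Mx+c'(g(x,0))\qquad\text{for all }x\in S(E)^k.
\end{equation}

We claim that $M'M$ is the identity modulo $p$. There may be no field over which $T'$ vanishes while $S$ does not, so we treat the factors of $T'$ one at a time. For $y'=(y_2,\dots,y_s)$ with $y_j\in S_{D_j}(E)^{l_j}$, put
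$$d_j(y')=c'(y_2,\dots,y_j,0,\dots,0)-c'(y_2,\dots,y_{j-1},0,\dots,0).$$
Then $c'=\sum_{j\geq2}d_j$, and $d_j(y')=0$ whenever $y_j=0$. By Theorem \ref{operations}, the natural self-map $x\mapsto d_j(g(x,0))$ of $S^k$ is given by an integer matrix $N_j$. Lemma \ref{separate} provides a field $E$ with $S_{D_j}(E)=0$ and $S(E)\neq0$. The matrix $N_j$ acts as zero on $S(E)^k$, so $N_j\equiv0$ modulo $p$. By \eqref{compose} and Theorem \ref{suslinconj} we also have $M'M+\sum N_j\equiv1$ modulo $p$. This proves the claim.

In the same way $MM'$ is the identity modulo $p$. Hence $k=l$ and $\det M$ is prime to $p$, so $M$ acts bijectively on $S(E)^k$ for every $E$. Consider the subfunctor of $S^k\times T$ defined by $Mx+c(y)=0$. The second projection maps it isomorphically onto $T$, while $f$ maps it isomorphically onto $\{0\}\times T'$. Thus $T\simeq T'$, and the induction hypothesis applies.
\end{proof}

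\begin{cor}\label{oneprime}
Let $G$ and $G'$ be simply connected groups of inner type $A$ with $S_G\simeq S_{G'}$. Let $\Gamma$ be a primary class whose index is divisible by $p^2$, where $p$ is not the characteristic of $F$. Then $m_\Gamma(G)=m_\Gamma(G')$.
\end{cor}

\begin{proof}
Choose a finite extension of $F$ of degree prime to $p$ which splits the prime-to-$p$ components of all the algebras involved. Restriction to this field is injective on the $p$-primary part of $\Br(F)$ and preserves the indices there. We may therefore assume that all indices are powers of $p$. The factors of index $1$ or $p$ do not contribute to $S_G$ and $S_{G'}$. By Proposition \ref{construct} and Lemma \ref{invariance}, the functor $S_A$ only depends on $\langle A\rangle$ up to isomorphism. We are then in the situation of Proposition \ref{ks}.
\end{proof}

\begin{thm}\label{main}
Let $G=\prod\SL_1(A_i)$ and $G'=\prod\SL_1(B_j)$, and assume that the characteristic of $F$ divides none of the indices of the $A_i$ and $B_j$. The following conditions are equivalent:
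\begin{enumerate}
\item $m_\Gamma(G)=m_\Gamma(G')$ for every primary class $\Gamma$ of non-prime index;
\item $G\times P\sim G'\times P'$, where $P$ and $P'$ are some products of norm one groups of algebras of prime degree;
\item the functors $E\mapsto G(E)/R$ and $E\mapsto G'(E)/R$ are isomorphic.
\end{enumerate}
If no prime $p\geq5$ divides one of these indices exactly once, they are also equivalent to:
\begin{enumerate}
\item[(4)] $G$ and $G'$ are stably birational.
\end{enumerate}
\end{thm}

\begin{proof}
For each primary class $\Gamma$, choose a division algebra $D_\Gamma$ whose class generates it. Propositions \ref{construct} and \ref{primary} give
$$G\sim\prod_\Gamma\SL_1(D_\Gamma)^{m_\Gamma(G)},$$
and likewise for $G'$. If (1) holds, let $P'$ be the product of the factors of prime degree in this decomposition of $G$, and let $P$ be the corresponding product for $G'$. Then (2) holds. Condition (2) implies (3) by Lemma \ref{invariance}, since $S_P$ and $S_{P'}$ vanish. Condition (3) implies (1) by Corollary \ref{oneprime}.

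Clearly (4) implies (2). Under the last hypothesis, the groups $P$ and $P'$ just constructed only involve algebras of degree $2$ or $3$. Semisimple groups of rank at most two are rational \cite{vosk}, so (1) implies (4).
\end{proof}

\begin{cor}\label{free}
Let $\Gamma$ range over the primary classes whose index is not prime and is prime to the characteristic. The stable birational classes of the groups $\SL_1(D_\Gamma)$ generate, under the product of varieties, a free commutative monoid of which they form a basis. In particular the powers of any one of these groups are pairwise not stably birational.
\end{cor}

\section{Torsors, generic splitting}

The variety $V_{A,a}$ has an $E$-point exactly when $a$ is a reduced norm of $A_E$. It thus plays for reduced norms the role that Severi--Brauer varieties play for Brauer classes, and Theorem \ref{key} gives the counterpart of Amitsur's theorem.

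\begin{thm}\label{amitsurnorms}
Let $A$ be any algebra and let $a\in F^\times$. The kernel of
$$H^1(F,\SL_1(A))\longrightarrow H^1(F(V_{A,a}),\SL_1(A))$$
is the cyclic subgroup generated by the class of $a$. Two torsors under $\SL_1(A)$ are stably birational if and only if their classes generate the same subgroup of $H^1(F,\SL_1(A))$.
\end{thm}

\begin{proof}
Put $E=F(V_{A,a})$. The class of $a$ lies in the kernel. Conversely, let $b\in F^\times$ be the reduced norm of some $x\in K_1(A_E)$. By Theorem \ref{key} we have $x=c+m\alpha$, whence $b=\Nrd(c)\,a^m$.

If $V_{A,a}\sim V_{A,b}$, then $V_{A,b}$ has a point over a purely transcendental extension of the infinite field $E$, hence over $E$. So the class of $b$ is a power of the class of $a$, and vice versa. The converse is Proposition \ref{construct}.
\end{proof}

We can also let the algebra vary. Recall that a positive integer is \emph{powerful} if no prime divides it exactly once.

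\begin{thm}\label{torsors}
Let $A$ and $B$ be algebras whose indices are powerful and prime to the characteristic. The varieties $V_{A,a}$ and $V_{B,b}$ are stably birational if and only if $\langle A\rangle=\langle B\rangle$ and the scalars $a$ and $b$ generate the same subgroup of $F^\times/N_A(F)$. When $A$ and $B$ have the same degree and are not division algebras, this holds if and only if $V_{A,a}$ and $V_{B,b}$ are birational.
\end{thm}

\begin{proof}
Assume that $V_{A,a}\sim V_{B,b}$. As above, both torsors have a point over $E=F(V_{A,a})$, so $\SL_1(A_E)\sim\SL_1(B_E)$. By Corollary \ref{noreduction} the indices of $A$ and $B$ do not change over $E$. Theorem \ref{main} then gives $\langle A_E\rangle=\langle B_E\rangle$, and $\langle A\rangle=\langle B\rangle$ by Corollary \ref{noreduction} again. Now $V_{B,b}\sim V_{A,b}$ by Proposition \ref{construct}, and Theorem \ref{amitsurnorms} shows that $a$ and $b$ generate the same subgroup. The remaining implications are in Proposition \ref{construct}.
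\end{proof}

\section{Motivic equivalence, birational criteria}

We finish with the absolutely simple groups, of inner and of outer type.

\subsection{Special linear groups}
Let $A$ and $B$ have the same degree. By \cite{dc} and Amitsur's theorem, $\SL_1(A)$ and $\SL_1(B)$ are motivically equivalent modulo $p$ if and only if $\langle A_p\rangle=\langle B_p\rangle$. Proposition \ref{construct}, Lemma \ref{invariance} and Corollary \ref{oneprime} therefore give the following.

\begin{crit}\label{critinner}
Let $A$ and $B$ be algebras of the same degree, with indices prime to the characteristic.
\begin{enumerate}
\item If $\SL_1(A)$ and $\SL_1(B)$ are motivically equivalent, they are stably birational. If they are moreover isotropic, they are birational.
\item If $\SL_1(A)$ and $\SL_1(B)$ are stably birational, they are motivically equivalent modulo every prime whose square divides $\ind A$ or $\ind B$.
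\end{enumerate}
In particular, when both indices are powerful, the two groups are motivically equivalent if and only if they are stably birational.
\end{crit}

Some condition on the indices is necessary, since the norm one groups of all quaternion algebras are rational.

\begin{ex}
Let $A$, $B$ and $C$ be the division algebras of degree $9$ over $\Q$ which are ramified at three given primes only, with local invariants
$$(\tfrac19,\tfrac19,\tfrac79),\qquad(\tfrac29,\tfrac29,\tfrac59),\qquad(\tfrac19,\tfrac49,\tfrac49).$$
As $[B]=2[A]$, the groups $\SL_1(A)$ and $\SL_1(B)$ are stably birational, although they are not isomorphic. The groups $\SL_1(A)$ and $\SL_1(C)$ are stably birational over every completion of $\Q$, but not over $\Q$.
\end{ex}

\subsection{Special unitary groups}
Assume that the characteristic of $F$ is not $2$. Let $K/F$ be a quadratic field extension, and let $B$ be a central simple $K$-algebra with a unitary $K/F$-involution $\tau$. The corestriction of $[B]$ to $F$ is zero, and $\SU(B,\tau)_K\simeq\SL_1(B)$ \cite{kmrt}.

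\begin{lem}\label{unitary}
\begin{enumerate}
\item The stable birational class of $\SU(B,\tau)$ only depends on $K$ and on $\langle B\rangle\subset\Br(K)$. This group is stably rational if $\ind B\leq2$.
\item Let $A$ be an algebra over $F$ whose index is divisible by $p^2$, where $p$ is a prime different from the characteristic. Then $\SL_1(A)$ is not stably birational to $\SU(B,\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The unitary group of $(B,\tau)$ is rational, by the Cayley transform. The reduced norm maps it onto the norm one torus of $K/F$, with kernel $\SU(B,\tau)$. By Merkurjev's norm principle \cite[Proposition 6.1]{mer95}, the image on $E$-points consists of the quotients $z/\tau(z)$ with $z\in\Nrd((B\otimes_FE)^\times)$. This image only depends on $\langle B\rangle$, so Lemma \ref{fibre} applies. If $\ind B\leq2$ we may thus assume that $B$ has degree $2$. The group then has rank one and is rational.

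(2) Suppose that $\SL_1(A)\sim\SU(B,\tau)$, so that $\SL_1(A_K)\sim\SL_1(B)$. If $p$ is odd, $A_p$ keeps its index over $K$. Lemma \ref{invariance} and Corollary \ref{oneprime} give $\langle(A_p)_K\rangle=\langle B_p\rangle$. Taking corestrictions we find $2[A_p]=0$, which is absurd.

Let $p=2$. Replace $F$ with an algebraic extension whose finite subextensions have odd degree and whose own finite extensions have $2$-power degree. The indices of $A$ and $B$ are now powers of $2$, and $\ind A\geq4$. The case $\ind B\leq2$ is impossible: by (1) the group $\SL_1(A)$ would be stably rational, against Lemma \ref{invariance} and Theorem \ref{suslinconj}. So $\ind B\geq4$, and Corollary \ref{oneprime} gives $\langle A_K\rangle=\langle B\rangle$. As before, $2[A]=0$.

Write $K=F(\sqrt d)$. Over the rational function field $F(s,u,v)$, the algebra $C=(d,s)\otimes(u,v)$ has index $4$. Let $E$ be the function field of $\SB(A\otimes C)$. Then $[A_E]=[C_E]$, and this class has index $4$ by \eqref{indred}. Over the quadratic extension $EK$ the index of $C$, and hence that of $B$, is at most $2$. Over $E$ we are therefore in the case already shown to be impossible.
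\end{proof}

\begin{crit}\label{critouter}
Let $G=\SU(B,\tau)$ be as above, with $B$ not split. Let $G'$ be either $\SL_1(B')$ or a special unitary group $\SU(B',\tau')$. Assume that the indices of $B$ and $B'$ are powerful and prime to the characteristic. Then $G$ and $G'$ are stably birational if and only if the centre of $B'$ is $F$-isomorphic to $K$ and $\langle B\rangle=\langle B'\rangle$ in $\Br(K)$.
\end{crit}

\begin{proof}
The condition is sufficient by Lemma \ref{unitary}(1). Conversely, assume that $G\sim G'$. If $B'$ were split, $G'$ would be stably rational, and so would $G_K=\SL_1(B)$, against Theorem \ref{main}. So $\ind B'$ is divisible by the square of a prime. Let $K'$ be the centre of $B'$, so that $G'_{K'}\simeq\SL_1(B')$. If $K'$ were not isomorphic to $K$, then $K\otimes_FK'$ would be a field, and Lemma \ref{unitary}(2) over $K'$ would give a contradiction. Hence $K'\simeq K$, and Theorem \ref{main} over $K$ gives $\langle B\rangle=\langle B'\rangle$.
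\end{proof}

\begin{thebibliography}{99}

\bibitem{amitsur} \textsc{Amitsur, S.}, \emph{Generic splitting fields of central simple algebras}, Ann. of Math. 62, 8--43, 1955.

\bibitem{bm} \textsc{Baek, S., Merkurjev, A.}, \emph{Suslin's Conjecture on the group $\SK_1$ of a central simple algebra}, arXiv:2612.28954, 2026.

\bibitem{blanchet} \textsc{Blanchet, A.}, \emph{Function fields of generalized Brauer--Severi varieties}, Comm. Algebra 19, 97--118, 1991.

\bibitem{dc11} \textsc{De Clercq, C.}, \emph{Classification of upper motives of algebraic groups of inner type $A_n$}, C. R. Math. Acad. Sci. Paris 349, 433--436, 2011.

\bibitem{dc} \textsc{De Clercq, C.}, \emph{\'Equivalence motivique des groupes alg\'ebriques semisimples}, Compos. Math. 153, 2195--2213, 2017; arXiv:1507.04384.

\bibitem{fulton} \textsc{Fulton, W.}, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{gms} \textsc{Garibaldi, S., Merkurjev, A., Serre, J.-P.}, \emph{Cohomological invariants in Galois cohomology}, University Lecture Series 28, AMS, 2003.

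\bibitem{gs} \textsc{Gille, P., Szamuely, T.}, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem{groth} \textsc{Grothendieck, A.}, \emph{Torsion homologique et sections rationnelles}, S\'eminaire C. Chevalley, Expos\'e 5, 1958.

\bibitem{kahn} \textsc{Kahn, B.}, \emph{Cohomological approaches to $SK_1$ and $SK_2$ of central simple algebras}, Doc. Math., Extra volume Suslin, 317--369, 2010.

\bibitem{kmrt} \textsc{Knus, M.-A., Merkurjev, A., Rost, M., Tignol, J.-P.}, \emph{The book of involutions}, AMS Colloquium Publications 44, 1998.

\bibitem{kollar} \textsc{Koll\'ar, J.}, \emph{Birational equivalence of Severi--Brauer varieties}, arXiv:2505.24720, 2025.

\bibitem{mer93} \textsc{Merkurjev, A.}, \emph{Generic element in $SK_1$ for simple algebras}, $K$-Theory 7, 1--3, 1993.

\bibitem{mer95} \textsc{Merkurjev, A.}, \emph{The norm principle for algebraic groups}, St. Petersburg Math. J. 7, 243--264, 1996.

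\bibitem{mer96} \textsc{Merkurjev, A.}, \emph{$R$-equivalence and rationality problem for semisimple adjoint classical algebraic groups}, Publ. Math. IH\'ES 84, 189--213, 1996.

\bibitem{mer99} \textsc{Merkurjev, A.}, \emph{Invariants of algebraic groups}, J. Reine Angew. Math. 508, 127--156, 1999.

\bibitem{mer06} \textsc{Merkurjev, A.}, \emph{The group $SK_1$ for simple algebras}, $K$-Theory 37, 311--319, 2006.

\bibitem{mpw} \textsc{Merkurjev, A., Panin, I., Wadsworth, A.}, \emph{Index reduction formulas for twisted flag varieties, I}, $K$-Theory 10, 517--596, 1996.

\bibitem{ms} \textsc{Merkurjev, A., Suslin, A.}, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46, 1011--1046, 1982.

\bibitem{platonov} \textsc{Platonov, V.}, \emph{The Tannaka--Artin problem and reduced $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. 40, 227--261, 1976.

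\bibitem{quillen} \textsc{Quillen, D.}, \emph{Higher algebraic $K$-theory, I}, Lecture Notes in Math. 341, 85--147, Springer, 1973.

\bibitem{suslin} \textsc{Suslin, A.}, \emph{$SK_1$ of division algebras and Galois cohomology}, Adv. Soviet Math. 4, 75--99, AMS, 1991.

\bibitem{suslin2} \textsc{Suslin, A.}, \emph{$K$-theory and $K$-cohomology of certain group varieties}, Adv. Soviet Math. 4, 53--74, AMS, 1991.

\bibitem{totaro} \textsc{Totaro, B.}, \emph{Birational geometry of quadrics}, Bull. Soc. Math. France 137, 253--276, 2009.

\bibitem{vosk} \textsc{Voskresenski\u{\i}, V.}, \emph{Algebraic groups and their birational invariants}, Translations of Mathematical Monographs 179, AMS, 1998.

\bibitem{wang} \textsc{Wang, S.}, \emph{On the commutator group of a simple algebra}, Amer. J. Math. 72, 323--334, 1950.

\end{thebibliography}

\end{document}
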